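# Eigenfunctions of almost every Riemannian metric: power savings and quantum unique ergodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold, almost every $C^k$ metric ($k$ large) satisfies the local Weyl law and Hörmander's sup-norm bound with a power saving. Almost every $C^\infty$ metric satisfies them with a saving $\lambda^{-c/\log\log\lambda}$. We also prove the quantum unique ergodicity conjecture of Rudnick and Sarnak for almost every smooth metric of negative curvature, and more generally for almost every Anosov metric. "Almost every" means prevalence in each conformal class.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. Put $P=\sqrt{-\Delta_g}$, and let $(\phi_\nu)$ be an orthonormal basis with $P\phi_\nu=\lambda_\nu\phi_\nu$. Write
$$E(\lambda,y)=\sum_{\lambda_\nu\le\lambda}|\phi_\nu(y)|^2=c_n\lambda^n+R(\lambda,y),\qquad c_n=(2\pi)^{-n}\operatorname{vol}(B^n).$$
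The theorem of Avakumović, Levitan and Hörmander gives $R=O(\lambda^{n-1})$, hence $\|\phi_\nu\|_\infty=O(\lambda_\nu^{(n-1)/2})$. Sogge and Zelditch [SZ] proved that for a Baire generic metric both $O$'s can be replaced by $o$'s. Much more is expected of a typical metric, in two directions.

**Power savings.** Bérard [Be] gained a factor $\log\lambda$ in $R$ in nonpositive curvature, and Canzani and Galkowski [CG1] did so under more general dynamical hypotheses. For typical metrics on a general manifold, the best known Weyl remainder is $O(\lambda^{n-1}(\log\lambda)^{-1/\Omega})$, with $\Omega=\Omega(n,k)>1$, for the counting function of a "predominant" $C^k$ metric [CG2]. That paper records the long-standing expectation of a power saving.

Power savings have been known in special situations, such as integrable systems, products and Hecke eigenfunctions [IS]. Ingremeau and Vogel [IV] obtained one for sup norms in negative curvature, after conjugating the Laplacian by a frequency-dependent random unitary operator.

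**Equidistribution.** Rudnick and Sarnak [RS] conjectured that in negative curvature all eigenfunctions equidistribute in phase space. This property is called quantum unique ergodicity (QUE). Lindenstrauss [Li] proved it for Hecke eigenfunctions on compact arithmetic surfaces. In variable curvature, the best known constraints on limit measures are entropy bounds [An, AN] and, on surfaces, full support [DJN]. See [No] for a recent survey.

### Results

Fix a smooth reference metric. For $\ell\ge1$ choose a maximal $2^{-\ell}$-separated set $\{x_{\ell,j}\}_{j\in J_\ell}$ and a smooth partition of unity $b_{\ell,j}\ge0$ with
$$\operatorname{supp}b_{\ell,j}\subset B(x_{\ell,j},2^{1-\ell}),\qquad \|b_{\ell,j}\|_{C^m}\le C_m2^{m\ell}.$$
Let $\xi_{\ell,j}$ be independent standard Gaussians. For $k\le\infty$ put
$$f=\sum_{\ell\geq1}\varepsilon_\ell\sum_{j\in J_\ell}\xi_{\ell,j}b_{\ell,j},\qquad 
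\varepsilon_\ell=\begin{cases}2^{-(k+1)\ell},&k<\infty,\\ 1/\ell!,&k=\infty.\end{cases}$$
Almost surely $\sup_{\ell,j}|\xi_{\ell,j}|/\ell<\infty$, so $f\in C^k$. Every $C^k$ neighbourhood of $0$ has positive probability.

A property holds for **almost every $C^k$ metric** if, for *every* $C^k$ metric $g_*$, the random metric $\mathbf g=e^{-2f}g_*$ has it almost surely. Such a property is prevalent in each conformal class in the sense of [HSY]. In particular, it holds on a $C^k$-dense set.

**Theorem 1.** There is $k_0(n)$ such that, for $k_0\le k\le\infty$, almost every $C^k$ metric on $M$ satisfies
$$\sup_{y\in M}|R(\lambda,y)|=O(\lambda^{n-1-\delta}),\qquad 
\delta=\begin{cases}\dfrac{n-1}{4k},&k<\infty,\\[2mm] \dfrac1{5\log\log\lambda},&k=\infty.\end{cases}$$
Consequently $\#\{\lambda_\nu\le\lambda\}=c_n\operatorname{vol}(M)\lambda^n+O(\lambda^{n-1-\delta})$, and every normalized eigenfunction of frequency $\lambda$ has sup norm $O(\lambda^{(n-1-\delta)/2})$.

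Let $\operatorname{Op}_h$ be a semiclassical quantization, and let $\mu_L$ be the Liouville probability measure on $S^*M$.

**Theorem 2.** For almost every $C^\infty$ metric the following holds. Suppose the geodesic flow is Anosov, as it is in negative curvature. If $\mu_i\to\infty$, $\|u_i\|_{L^2}=1$ and $\|(\Delta+\mu_i^2)u_i\|_{L^2}=o(\mu_i/\log\mu_i)$, then
$$\langle\operatorname{Op}_{1/\mu_i}(a)u_i,u_i\rangle\longrightarrow\int_{S^*M}a\,d\mu_L\qquad\text{for all }a\in C_c^\infty(T^*M).$$
In particular, QUE holds.

To my knowledge, no closed manifold of dimension at least two was previously known to satisfy QUE for all eigenfunctions. The quasimode width is optimal: on every Anosov surface and for every $\epsilon>0$, some quasimodes of width $\epsilon\mu/\log\mu$ fail to equidistribute [EN].

The theorems say nothing about any prescribed metric, such as a hyperbolic one. For $k=\infty$, the saving in Theorem 1 beats every power of $\log\lambda$ but is not a fixed power of $\lambda$.

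### Method

At frequency $\lambda$ we resample one scale of $f$. This acts like a potential $\sum\omega_jb_j$. A path acquires the phase $e^{-i\tau\cdot\omega}$, where $\tau_j$ is the integral of $b_j$ along it. Paths with different occupation vectors $\tau$ are almost orthogonal as functions of $\omega$.

For Theorem 1 we use only that $\tau$ is nonnegative, with total mass at most the elapsed time. No description of the long-time dynamics is needed, so the Ehrenfest time is no obstacle.

For Theorem 2 we show that only $e^{o(T)}$ geodesics of length $T$ share an occupation vector. This bounds the second moment of a non-unitary propagator at any multiple of the Ehrenfest time. Subharmonicity turns that bound into a statement about every eigenfunction.

WKB analysis at such times is due to Anantharaman [An]. Faure and Weich [FW, Appendix C] discuss the conjecture that the diagonal approximation holds generically at these times. Random phases produced by perturbations are used in [CJT, Go, IV].

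## 2. Preliminaries

### 2.1. Short-time estimates

A *family* $\mathcal K$ is a relatively compact Borel set of $C^k$ metrics, any two of which give lengths differing by a factor at most $1.1$. Each condition $\sup|\xi_{\ell,j}|/\ell\le m$ confines $\mathbf g$ to a compact set. Hence $\mathbf g$ almost surely lies in one of countably many families, and it suffices to work on the event $\mathbf g\in\mathcal K$.

Constants are uniform over $\mathcal K$, and $\lambda$ is always large. Fix $0<r_0<1/100$ such that all injectivity radii in $\mathcal K$ exceed $100r_0$.

Choose $0\le\kappa\in C_c^\infty((r_0,2r_0))$ so that $\rho(s)=\int\kappa(t)e^{-its}dt$ satisfies $\int|\rho|^2=1$. Then $|\rho|\ge c>0$ on $[-1,1]$. Put $\rho_\mu(s)=\rho(s-\mu)+\rho(-s-\mu)$ and
$$v_{y,\mu}=\mu^{-\frac{n-1}2}\rho_\mu(P)\delta_y=2\mu^{-\frac{n-1}2}\int\kappa(t)e^{it\mu}\cos(tP)\delta_y\,dt.$$
By finite propagation speed, $v_{y,\mu}$ is supported in $B(y,2r_0)$ and depends only on the metric there. Also fix $\psi$ with $\widehat\psi\in C_c^\infty((-12r_0,12r_0))$ even and equal to $1$ on $[-6r_0,6r_0]$.

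We use three standard consequences of the Hadamard parametrix ([Hö, §§17.4–17.5]; see also [So, Lemma 5.1.3]).

* **(H1)** $E(\mu+1,y)-E(\mu,y)\le C(1+|\mu|)^{n-1}$. Hence $\|(1+|P-\mu|)^mv_{y,\mu}\|\le C_m$.
* **(H2)** With $r=d(y,\cdot)$, we have $v_{y,\mu}=e^{i\mu r}\alpha+O_{L^2}(\mu^{-1})$, where $\alpha$ is supported in $\{r_0\le r\le2r_0\}$ and bounded in $C^2$. If $k=\infty$, one can take $\alpha$ bounded in $C^\infty$ and the error $O(\mu^{-\infty})$.
* **(H3)** $(\psi*E(\cdot,y))(\lambda)=c_n\lambda^n+O(\lambda^{n-2}\log\lambda)$.

Apart from the last sentence of (H2), these need only a number of terms of the parametrix depending on $n$. They therefore hold uniformly on $\mathcal K$ once $k\ge k_0(n)$. We also require $k_0\ge n+10$.

### 2.2. Resampling one scale

Given $\lambda$, we shall choose a scale $\ell$ and a subset $J\subset J_\ell$ such that
$$N=2^\ell,\qquad \sigma=N\log\lambda\le\lambda\varepsilon_\ell,\qquad Q=N^3(\log\lambda)^2\le\lambda^{1/2}.\tag{1}$$
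Write $b_j=b_{\ell,j}$. For $\omega\in\mathbb R^J$ and a metric $g$, put
$$W_\omega=\sum_{j\in J}\omega_jb_j,\qquad g_\omega=e^{-2W_\omega/\lambda}g.$$
Call $\omega$ *tame* if $|\omega|_\infty\le2\sigma\log\lambda$. In that case $\|W_\omega\|_{C^2}\le CQ$. An *admissible Gaussian* is a Gaussian vector $\omega$ with covariance $\sigma^2I$ and tame mean.

**Lemma 3.** For every Borel set $\mathcal B$ of metrics,
$$\mathbb P(\mathbf g\in\mathcal K\cap\mathcal B)\le O(\lambda^{-\infty})+\sup\mathbb P(\omega\text{ is tame and }g_\omega\in\mathcal K\cap\mathcal B),$$
where the supremum is over $g\in\mathcal K$ and admissible Gaussians $\omega$.

*Proof.* Since $\sigma/\lambda\le\varepsilon_\ell$, the metric $\mathbf g$ has the law of $g'_\zeta$, where $\zeta\sim\mathcal N(0,\sigma^2I)$ and $g'$ is an independent random metric. Outside probability $O(\lambda^{-\infty})$, the vector $\zeta$ lies in the cube $|\zeta|_\infty\le\sigma\log\lambda$.

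Condition on $g'$. If no $\zeta^0$ in the cube has $g'_{\zeta^0}\in\mathcal K$, the cube contributes nothing. Otherwise choose such a $\zeta^0$, and set $g=g'_{\zeta^0}$ and $\omega=\zeta-\zeta^0$. ∎

For $g\in\mathcal K$ define
$$H=H_g=\frac{-\Delta_g-\lambda^2}{2\lambda}=(P-\lambda)+\frac{(P-\lambda)^2}{2\lambda}.$$

**Lemma 4.** For tame $\omega$ and $u\in H^2(M)$,
$$\|(H+W_\omega-H_{g_\omega})u\|\le CQ^2\lambda^{-1}\big(\|u\|+\|H_{g_\omega}u\|\big).$$

*Proof.* Write $W=W_\omega$. The conformal change formula reads $\Delta_g=e^{-2W/\lambda}\Delta_{g_\omega}+(n-2)\lambda^{-1}\nabla W\cdot\nabla$. Hence
$$H=e^{-2W/\lambda}H_{g_\omega}+\frac\lambda2\big(e^{-2W/\lambda}-1\big)-\frac{n-2}{2\lambda^2}\nabla W\cdot\nabla.$$
The middle term is $-W+O(Q^2/\lambda)$. Integration by parts gives $\|\nabla u\|\le C\lambda(\|u\|+\|H_{g_\omega}u\|)$. ∎

### 2.3. Occupation vectors

Let $(r,\theta)$ be polar coordinates for $g$ about $y$. Write $d\mathrm{vol}=\Theta\,dr\,d\theta$ and $X=\nabla r$, so that $X\log\Theta=\Delta r$. For $0\le t<r$ define
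$$\tau_j(t;r,\theta)=\int_{r-t}^rb_j(s,\theta)\,ds,\qquad G_0=\Theta^{-1/2}e^{-i\tau\cdot\omega}.$$
Since $(\partial_t+X)\tau_j=b_j$, direct computation gives, for any function $c(t,x)$,
$$(i\partial_t-H-W_\omega)(e^{i\lambda r}G_0c)=e^{i\lambda r}\Big(iG_0(\partial_t+X)c+\frac1{2\lambda}\Delta(G_0c)\Big).\tag{2}$$

## 3. Proof of Theorem 1

Take $\ell$ maximal with $2^\ell\log\lambda\le\lambda\varepsilon_\ell$. Then $N=\lambda^{1/(k+2)+o(1)}$ if $k<\infty$, and $N=\lambda^{(\log2+o(1))/\log\log\lambda}$ if $k=\infty$. Put $T=T(\lambda)=\lambda^{1.1\delta}$. Using $k\ge n+10$ and $0.66<\log2$, we obtain (1) and
$$T^3=o(N^{n-1}),\qquad T^2Q^2\le\lambda.\tag{3}$$

### 3.1. A concentration inequality

The *spectrum* of a bounded or square-integrable function $F$ on $\mathbb R^J$ is the support of the distribution $\int F(\omega)e^{i\tau\cdot\omega}d\omega$. Thus $e^{-i\tau\cdot\omega}$ has spectrum $\{\tau\}$. For $S\subset J$ write $\tau(S)=\sum_{j\in S}\tau_j$.

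**Lemma 5.** Let $(S_q)$ be finitely many subsets of $J$, each with at most $C_0N$ elements, such that every $j$ lies in at most $C_0$ of them. Let $t\ge r_0$. Let $p_q$ be functions on $\mathbb R^J$ with $\sum_q|p_q|^2\le B^2$, where $p_q$ has spectrum in
$$\Sigma_q(t)=\{\tau\in[0,\infty)^J:\ \tau(J)\le t,\ \tau(S_q)\ge r_0\}.$$
Then, for an admissible Gaussian, $p=\sum_qp_q$ satisfies $|p(\omega)|\le CB\sqrt t\log\lambda$ outside probability $O(\lambda^{-\infty})$.

*Proof.* Let $w_0$ be the square root of the density of $\omega$. Let $w$ be its orthogonal projection onto the functions with spectrum in the cube
$$\mathcal Q=\{|\tau|_\infty\le r_0/(3C_0N)\}.$$
After normalization, $|\widehat{w_0}|^2$ is a centred Gaussian density with covariance $(2\sigma)^{-2}I$. Hence
$$\|w\|_2\le1,\qquad\|w-w_0\|_2^2\le2|J|e^{-c(\log\lambda)^2}=O(\lambda^{-\infty}).$$

Let $m=\lceil(\log\lambda)^2\rceil$. For $1\le d\le m$, the function $p_qp^{d-1}w\in L^2$ has spectrum in $\Omega_q=\Sigma_q(mt)+\mathcal Q$.

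Each point $\tau$ lies in at most $3C_0mt/r_0$ of the sets $\Omega_q$. To see this, fix one decomposition $\tau=\tau'+\tau''$ with $\tau'\ge0$, $\tau'(J)\le mt$ and $\tau''\in\mathcal Q$. Whenever $\tau\in\Omega_q$ we have $\tau(S_q)\ge2r_0/3$, and so $\tau'(S_q)\ge r_0/3$. On the other hand, $\sum_q\tau'(S_q)\le C_0mt$.

Plancherel's theorem and the Cauchy–Schwarz inequality now give
$$\|p^dw\|_2^2\le Cmt\sum_q\|p_qp^{d-1}w\|_2^2\le CmtB^2\|p^{d-1}w\|_2^2.$$
Thus $\|p^mw\|_2\le(CmtB^2)^{m/2}$. On the set where $|p|>e(CmtB^2)^{1/2}$, the $L^2$ norm of $w$ is at most $e^{-m}$. That set has probability at most $(e^{-m}+\|w-w_0\|_2)^2$. ∎

### 3.2. Return amplitudes

Define
$$\Gamma_g(y,\lambda,t)=\langle e^{-it(P-\lambda)}v_{y,\lambda},v_{y,\lambda}\rangle=\lambda^{1-n}\int e^{-it(s-\lambda)}|\rho_\lambda(s)|^2\,dE(s,y).$$

**Proposition 6.** Uniformly in $y\in M$ and $6r_0\le t\le3T$,
$$\mathbb P\big(\mathbf g\in\mathcal K,\ |\Gamma_{\mathbf g}(y,\lambda,t)|>T^{-1}\log\lambda\big)=O(\lambda^{-\infty}).$$

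*Proof.* Fix $g_1\in\mathcal K$. Let $J$ consist of those $j$ for which $\operatorname{supp}b_j$ misses $B_{g_1}(y,3r_0)$. By Lemma 3, it suffices to fix $g\in\mathcal K$ and an admissible Gaussian, and to estimate $\Gamma_{g_\omega}$ when $\omega$ is tame and $g_\omega\in\mathcal K$.

The metrics $g$ and $g_\omega$ agree on $B_g(y,2.5r_0)$, so $v=v_{y,\lambda}$ does not depend on $\omega$. Also, $J$ contains every $j$ for which $\operatorname{supp}b_j$ meets $\{r\ge5r_0\}$.

*Step 1: reduction to a potential.* Let $U_\omega(s)=e^{-is(H+W_\omega)}$, acting on $L^2(M,g)$. By (H1) for $g_\omega$ and Lemma 4, the function $e^{-is(P_{g_\omega}-\lambda)}v$ solves $i\partial_su=(H+W_\omega)u$ up to an $L^2$ error $O(Q^2/\lambda)$. Duhamel's formula gives
$$\Gamma_{g_\omega}(y,\lambda,t)=\langle U_\omega(t)v,v\rangle+O(TQ^2/\lambda).$$

Put $t_1=6r_0$. Apply (H2), and (2) with $c(s;r,\theta)=(\Theta^{1/2}\alpha)(r-s,\theta)$. We obtain $U_\omega(t_1)v=u_\omega+O_{L^2}(Q^2/\lambda)$, where
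$$u_\omega(x)=e^{-i\tau(t_1;x)\cdot\omega}u_0(x).$$
Here $u_0$ is bounded, independent of $\omega$, and supported in $\{7r_0\le r\le8r_0\}$. By (3),
$$\Gamma_{g_\omega}(y,\lambda,t)=p(\omega)+O(1/T),\qquad p(\omega)=\langle U_\omega(t-t_1)u_\omega,v\rangle.\tag{4}$$
The function $p$ is defined for all $\omega\in\mathbb R^J$.

*Step 2: decomposition into sectors.* Partition the unit sphere at $y$ into the Voronoi cells $V_q$ of a maximal $1/N$-separated set. Let $\chi_q$ be the indicator of $\{7r_0\le r\le8r_0,\ \theta\in V_q\}$. Then $p=\sum p_q$, where
$$p_q(\omega)=\langle U_\omega(t-t_1)\chi_qu_\omega,v\rangle.$$
By unitarity, for every $\omega$,
$$\sum_q|p_q|^2\le\max_q\|\chi_qu_0\|^2\sum_q\|\chi_qU_\omega(t_1-t)v\|^2\le CN^{1-n}.$$
Let $S_q$ be the set of $j$ for which $\operatorname{supp}b_j$ meets $\{5r_0\le r\le6r_0,\ \theta\in V_q\}$. These sets have $O(N)$ elements and bounded overlap. If $\chi_q(x)=1$, the radial segment defining $\tau(t_1;x)$ crosses this sector. Hence $\tau(t_1;x)\in\Sigma_q(t_1)$.

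*Step 3: $p_q$ has spectrum in $\Sigma_q(t)$.* Put $s=t-t_1\ge0$. Trotter's formula gives the strong limit
$$U_\omega(s)=\lim_{m\to\infty}\big(e^{-isH/m}e^{-isW_\omega/m}\big)^m.$$
For fixed $m$, approximate the maps $x\mapsto(b_j(x))_{j\in J}$ and $x\mapsto\tau(t_1;x)$ uniformly by simple functions with values in their ranges. For the second map, do this on $\{\chi_q=1\}$.

The matrix element then becomes a finite linear combination of exponentials $e^{-i\tau\cdot\omega}$. Each frequency is an element of $\Sigma_q(t_1)$ plus $m$ nonnegative vectors of mass at most $s/m$, so it lies in $\Sigma_q(t)$. Bounded pointwise limits preserve the property of having spectrum in a given closed set. This proves the claim.

Lemma 5 and (3) now give $|p|\le C(TN^{1-n})^{1/2}\log\lambda=o(T^{-1}\log\lambda)$ outside probability $O(\lambda^{-\infty})$. Together with (4), this proves the proposition. ∎

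### 3.3. The Tauberian step

For $|t|\le3T$, the function $\Gamma_g$ is Lipschitz in $(y,\lambda,t)$ with constant $O(\lambda^C)$, by (H1) and elliptic estimates for $\nabla\phi_\nu$. Apply Proposition 6 on nets of polynomially small mesh, and use the Borel–Cantelli lemma. Almost surely on $\{\mathbf g\in\mathcal K\}$, we get $|\Gamma_{\mathbf g}|\le2T^{-1}\log\lambda$ for all large $\lambda$, all $y$, and $6r_0\le t\le2T$. Negative times follow by complex conjugation.

Fix such a metric and suppress $y$. The term $\rho(-s-\mu)$ is negligible for $s\ge0$. Thus, for $|\mu-\lambda|\le T=T(\lambda)$,
$$\Big|\int e^{its}|\rho(s-\mu)|^2dE(s)\Big|\le C\lambda^{n-1}\begin{cases}1,&|t|\le6r_0,\\ T^{-1}\log\lambda,&6r_0\le|t|\le T.\end{cases}\tag{5}$$

Choose a Schwartz function $\psi_1\ge0$ with $\psi_1\ge1$ on $[-1,1]$ and $\operatorname{supp}\widehat{\psi_1}\subset[-1,1]$. Integrate $\psi_1(T(s-\mu))$ against $|\rho(s-\mu)|^2dE(s)$ and use (5). It follows that the interval $[\mu-1/T,\mu+1/T]$ has $dE$-mass $O(\lambda^{n-1}T^{-1}\log\lambda)$.

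Put $\psi_T(s)=T\psi(Ts)$. Using this mass bound for $|s|\le1$ and (H1) for $|s|>1$, we obtain
$$|E(\lambda)-\psi_T*E(\lambda)|\le\int|\psi_T(s)|\,|E(\lambda)-E(\lambda-s)|\,ds\le C\lambda^{n-1}T^{-1}\log\lambda.\tag{6}$$

Let $F$ be the primitive of $\psi_T-\psi$ that vanishes at $\pm\infty$. Then $|F(s)|\le C_m(1+|s|)^{-m}$, uniformly in $T$. Its Fourier transform $(\widehat\psi(t/T)-\widehat\psi(t))/(it)$ is supported in $6r_0\le|t|\le T$ and has $L^1$ norm $O(\log T)$. Since $\int|\rho|^2=1$,
$$(\psi_T-\psi)*E(\lambda)=\iint F(\lambda-s)|\rho(s-\mu)|^2\,dE(s)\,d\mu.$$
By (5), the region $|\mu-\lambda|\le T^{1/20}$ contributes $O(\lambda^{n-1}T^{-19/20}(\log\lambda)^2)$. By (H1) and the rapid decay of $F$ and $\rho$, the rest contributes $O(\lambda^{n-1}/T)$.

Combining this with (6) and (H3) gives, uniformly in $y$,
$$R(\lambda,y)=O\big(\lambda^{n-1-1.045\delta}(\log\lambda)^2\big)=O(\lambda^{n-1-\delta}).$$
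Integration over $M$ gives the Weyl law. For a normalized eigenfunction $\phi$ of frequency $\lambda$, the value $|\phi(y)|^2$ is at most the jump of $R(\cdot,y)$ at $\lambda$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1. Setup

Now $k=\infty$. Fix a real $a\in C_c^\infty(T^*M)$ and $\eta>0$. For a metric $g$, let $\bar a_g=\int a\,d\mu_L$ and $a_0=a-\bar a_g$, and let $\Phi^t$ be the geodesic flow.

An Anosov metric has no conjugate points [Kl], so polar coordinates are global on the universal cover $\widetilde M$. We need two further classical facts.

**(A1)** On $\{r\ge r_0/2\}$ we have $|\nabla^2r|\le C$. For $s\ge0$, the maps $(r,\theta)\mapsto(r-s,\theta)$ have differentials bounded by $C$ wherever $r-s\ge r_0/2$.

The first assertion is the Riccati bound for manifolds without conjugate points. The second says that $|Y(s)|\le C|Y(t)|$ for $r_0/2\le s\le t$, for normal Jacobi fields with $Y(0)=0$. In negative curvature this follows from convexity. In the Anosov case the vertical bundle is transverse to the stable bundle, so $|(Y,Y')|$ is nondecreasing up to a constant factor, while $|Y'|\le C|Y|$ by the first assertion. See [Eb, Kl].

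**(A2)** There are $\beta\in(0,1)$ and $C$ such that
$$\int_{S^*M}\exp\Big(\beta'\int_0^Ta_0\circ\Phi^t\,dt\Big)d\mu_L\le Ce^{\eta\beta T}\qquad(0\le\beta'\le\beta,\ T\ge0).$$

Indeed, the large deviation theorem for Anosov flows [Ki] gives $\mu_L\{\int_0^Ta_0\circ\Phi^t\,dt>\eta T\}\le Ce^{-cT}$ for some $c>0$. It suffices to take $\beta\|a_0\|_\infty\le c$.

After a further countable decomposition, we may assume that $\mathcal K$ consists of Anosov metrics satisfying (A1) and (A2) with the same $C$ and $\beta$. Set
$$L=\frac{2(n+2)}{\beta\eta},\qquad T=L\log\lambda,\qquad\ell=\lfloor\sqrt{\log\lambda}\rfloor,\qquad J=J_\ell,\qquad D=\sigma(\log\lambda)^2.$$
Then (1) holds, the quantities $N,|J|,\sigma,Q,D$ are all $\lambda^{o(1)}$, and $\log T=o(\log N)$.

Fix $g\in\mathcal K$, and let $\Pi=\mathbf 1_{[\lambda-D,\lambda+D]}(P)$. Let $A$ be the self-adjoint part of $\operatorname{Op}_{1/\lambda}(a)-\bar a_g$ on $L^2(M,g)$. Changing $A$ by $O(\lambda^{-\infty})$, we assume that its kernel is supported within distance $r_0/4$ of the diagonal, so that it lifts to $\widetilde M$. For $z\in\mathbb C$ put
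$$V_\omega(z)=\exp\big(-iT(H+W_\omega+zA)\big).$$

**Proposition 7.** Uniformly over $g\in\mathcal K$, admissible Gaussians, and $|z|\le\beta/2$ with $\operatorname{Im}z\ge0$,
$$\mathbb E\big[\mathbf 1_{\rm tame}\|V_\omega(z)\Pi\|_{\rm HS}^2\big]\le\lambda^{n-1+o(1)}e^{\eta\beta T}.$$

What matters is that the exponent $n-1$ does not depend on $L$. We prove the proposition in §§4.2–4.4.

### 4.2. Few geodesics share an occupation vector

Fix $x,y\in M$. Let $\mathcal C$ be the set of unit speed geodesics $\gamma$ from $x$ to $y$ with length in $[T+r_0,T+2r_0]$. Put $\tau_j(\gamma)=\int_0^Tb_j(\gamma(s))\,ds$.

**Lemma 8.** There is $c_1>0$ such that, uniformly in $x,y$ and $\gamma\in\mathcal C$,
$$\#\{\gamma'\in\mathcal C:\ |\tau(\gamma')-\tau(\gamma)|_\infty<c_1/N\}\le e^{o(T)}=\lambda^{o(1)}.$$

*Proof.* An arc of length $1/N$ meets at most $C$ of the supports of the $b_j$, and $\sum b_j=1$. Take $c_1=1/C$, and let $\gamma'$ be in the set to be counted. Every subarc of $\gamma'([0,T])$ of length $1/N$ meets the support of some $b_j$ with $\tau_j(\gamma')\ge c_1/N$. For this $j$ we have $\tau_j(\gamma)>0$. Hence $\gamma'([0,T])$ lies within $C/N$ of $\gamma([0,T])$.

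We next compare directions. Cut $\gamma([0,T])$ into $m\le CT$ arcs of length at most $r_0$. Given $s_0\in[0,T-r_0]$, take $m+1$ equally spaced points on $\gamma'([s_0,s_0+r_0])$. Two of them lie within $C/N$ of the same arc, and their distance is between $r_0/m$ and $r_0$. At these points the tangent vector of $\gamma'$ is therefore within $CT/N$ of a tangent vector of $\gamma$, up to sign.

Extend both geodesics to all times. Put $\Lambda=c_2\log N$, with $c_2>0$ small. By Gronwall's inequality, an initial discrepancy $CT/N$ remains $o(1)$ for times up to $\Lambda+1$. So there are a sign and a number $s_1\in r_0\mathbb Z\cap[-1,T+1]$ such that
$$d\big(\gamma'(s_0+s),\gamma(s_1\pm s)\big)\le2r_0\qquad(0\le s\le\Lambda).$$

Record the sign and $s_1$ for each $s_0\in\Lambda\mathbb Z\cap[0,T-r_0]$. Since $\log T=o(\Lambda)$, the number of possible records is at most
$$(CT)^{1+T/\Lambda}=e^{o(T)}.$$
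Two geodesics with the same record stay within $4r_0$ of each other on $[0,T-r_0]$. Their remaining pieces have length at most $3r_0$ and end at $y$. They are thus homotopic with fixed endpoints. As there are no conjugate points, they coincide. ∎

### 4.3. WKB on the universal cover

Lift $y$ to $\widetilde M$ and work in the region
$$0\le t\le T,\qquad r_0/2\le r-t\le3r_0.$$
Call a function on this region *mild* if it and each of its spatial covariant derivatives are bounded by $\lambda^{o(1)}$, uniformly in all parameters. A *mild polynomial* is a polynomial in $\omega$ with mild coefficients and degree bounded independently of $\lambda$. It has $\lambda^{o(1)}$ terms, so it is mild for tame $\omega$.

**Lemma 9.** The function $r$ is mild. If $c(0,\cdot)$ and $(\partial_t+X)c$ are mild, then so is $c$.

*Proof.* For $m\ge3$, differentiate $|\nabla r|^2=1$ covariantly $m$ times and commute derivatives. The terms involving derivatives of $r$ of order at least $m$ are $\nabla_X\nabla^mr$ and the contractions of each slot of $\nabla^mr$ with $\nabla X$. Together they form the Lie derivative $\mathcal L_X\nabla^mr$. Thus $\mathcal L_X\nabla^mr$ is a universal polynomial in $\nabla r,\dots,\nabla^{m-1}r$, the curvature and its covariant derivatives.

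Integrate this identity along the flow of $X$, starting from the sphere $r=r_0/2$. By (A1), transporting covariant tensors forward along this flow increases their norms by at most a constant factor. Induction gives $|\nabla^mr|\le C_m(1+r)^{C_m}$, so $r$ is mild.

Similarly, $(\partial_t+\mathcal L_X)\nabla^mc-\nabla^m(\partial_t+X)c$ is a linear combination of the $\nabla^dc$ with $d<m$, with mild coefficients. The same integration and induction prove the second assertion. ∎

Put
$$\Psi(t;r,\theta)=\int_{r-t}^ra_0(\Phi^s(y,\theta))\,ds,\qquad G=G_0e^{-iz\Psi}.$$
By Lemma 9, the functions $\log\Theta$, $\tau_j$ and $\Psi$ are mild. Hence $\log G=-\frac12\log\Theta-i\tau\cdot\omega-iz\Psi$ is a mild polynomial. Moreover,
$$|G|^2=\Theta^{-1}e^{2\operatorname{Im}z\,\Psi}\le e^{CT},\tag{7}$$
and $|G|$ does not depend on $\omega$.

For any fixed $K$ and any $b$ supported in $\{r_0\le r-t\le2r_0\}$,
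$$A(e^{i\lambda r}b)=e^{i\lambda r}\big(a_0(x,dr)b+\lambda^{-1}A_1b\big)+O\big(\lambda^{-K+o(1)}\|b\|_{C^K}\big),\tag{8}$$
where $A_1$ is a differential operator of order less than $K$ with mild coefficients. To see this, put $h=1/\lambda$. In charts, $A+\bar a_g$ has the form $u\mapsto\int\mathsf k(x,w;h)u(x+hw)\,dw$, where $\mathsf k$ is uniformly smooth in $x$ and Schwartz in $w$, and $\int\mathsf k\,e^{iw\cdot\xi}dw=a(x,\xi)+O(h)$. Expand $e^{i(r(x+hw)-r(x))/h}b(x+hw)$ in $h$ by Taylor's formula. The coefficients and the remainder are polynomially bounded in $w$ and in derivatives of $r$, which gives (8).

By (2) and (8), for tame $\omega$ and a mild polynomial $c$ with that support,
$$(i\partial_t-H-W_\omega-zA)(e^{i\lambda r}Gc)=e^{i\lambda r}G\big(i(\partial_t+X)c+\lambda^{-1}\mathcal Rc\big)+O(\lambda^{-K+o(1)}e^{CT}).$$
Here $\mathcal R=G^{-1}(\tfrac12\Delta-zA_1)G$ is a differential operator whose coefficients are mild polynomials, and the constant $C$ in $e^{CT}$ is independent of $K$.

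Let $|\mu-\lambda|\le D+1$, and take $\alpha$ from (H2) for $v_{y,\mu}$. Solve successively
$$(\partial_t+X)c^{(0)}=0,\qquad c^{(0)}|_{t=0}=\Theta^{1/2}e^{i(\mu-\lambda)r}\alpha,$$
$$(\partial_t+X)c^{(m)}=i\mathcal Rc^{(m-1)},\qquad c^{(m)}|_{t=0}=0.$$
Applying Lemma 9 to each coefficient shows that $c=\sum_{m<K}\lambda^{-m}c^{(m)}$ is a mild polynomial. It is supported in $\{r_0\le r-t\le2r_0\}$. For tame $\omega$, the function $e^{i\lambda r}Gc$ solves the evolution equation with error $O(\lambda^{-K+o(1)}e^{CT})$.

Sum this function over the lifts of each point of $M$. At most $e^{CT}$ lifts contribute, and the propagator has norm at most $e^{CT}$ on $[0,T]$. Fix $K$ sufficiently large in terms of $L$. Duhamel's formula then gives, for tame $\omega$,
$$V_\omega(z)v_{y,\mu}(x)=\sum_{\tilde x\mapsto x}(e^{i\lambda r}Gc)(T,\tilde x)+O_{L^2}(\lambda^{-1}).\tag{9}$$

### 4.4. The second moment

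The lifts contributing to (9) correspond to the geodesics $\gamma\in\mathcal C$, and $\tau(T;\tilde x)=\tau(\gamma)$. The sum therefore has the form
$$\sum_{\gamma\in\mathcal C}w_\gamma\,e^{-i\tau(\gamma)\cdot\omega}\,q_\gamma(\omega),\qquad w_\gamma=|G(T,\tilde x)|,$$
where the polynomials $q_\gamma$ have bounded degree and coefficients of size at most $\lambda^{o(1)}$.

For any polynomial $q$, shifting the contour in the Gaussian integral gives
$$\big|\mathbb E\,e^{-i\tau\cdot\omega}q(\omega)\big|=e^{-\sigma^2|\tau|^2/2}\,\big|\mathbb E\,q(\omega-i\sigma^2\tau)\big|.$$
Apply this with $q=q_\gamma\overline{q_{\gamma'}}$ and $\tau=\tau(\gamma)-\tau(\gamma')$, noting that $|\tau|\le2T$. The second moment of the sum is at most
$$\lambda^{o(1)}\sum_{\gamma,\gamma'}w_\gamma w_{\gamma'}\,e^{-\sigma^2|\tau(\gamma)-\tau(\gamma')|^2/2}.$$

The pairs with $|\tau(\gamma)-\tau(\gamma')|_\infty\ge c_1/N$ contribute at most $e^{CT}e^{-c_1^2(\log\lambda)^2/2}=O(\lambda^{-\infty})$. For the other pairs, use $2w_\gamma w_{\gamma'}\le w_\gamma^2+w_{\gamma'}^2$ and Lemma 8. They contribute at most $\lambda^{o(1)}\sum_\gamma w_\gamma^2$.

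Integrate over $x\in M$ and unfold to $\widetilde M$. The factor $\Theta^{-1}$ in (7) cancels the volume density. Also, $\Psi(T;r,\theta)$ differs by $O(1)$ from the integral of $a_0$ over the time interval $[0,T]$. Hence
$$\mathbb E\big[\mathbf 1_{\rm tame}\|V_\omega(z)v_{y,\mu}\|^2\big]\le1+\lambda^{o(1)}\int_{S_y^*M}\exp\Big(2\operatorname{Im}z\int_0^Ta_0(\Phi^t(y,\theta))\,dt\Big)d\theta.$$

Finally, $\Pi\le C\int_{|\mu-\lambda|\le D+1}|\rho_\mu(P)|^2d\mu$. Therefore
$$\|V_\omega(z)\Pi\|_{\rm HS}^2\le C\lambda^{n-1}\int_{|\mu-\lambda|\le D+1}\int_M\|V_\omega(z)v_{y,\mu}\|^2\,dy\,d\mu.$$
Since $0\le2\operatorname{Im}z\le\beta$, (A2) completes the proof of Proposition 7. ∎

### 4.5. From non-unitary bounds to time averages

**Lemma 10.** Let $B$ be self-adjoint, let $A$ be bounded and self-adjoint, and put $V(z)=e^{-iT(B+zA)}$. For every unit vector $u$ and every $s>0$,
$$\int_0^T\langle Ae^{-itB}u,e^{-itB}u\rangle\,dt\le\frac2{\pi s}\log\Big(\frac12\int_0^\pi\|V(se^{i\vartheta})u\|^2\sin\vartheta\,d\vartheta\Big).$$

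*Proof.* The vector-valued function $V(z)u$ is entire and never zero. So $F(z)=\log\|V(z)u\|$ is smooth and subharmonic. It vanishes on $\mathbb R$ by unitarity. By Duhamel's formula, the left side of the claimed inequality equals $\partial F/\partial(\operatorname{Im}z)$ at $0$.

Put $m(s)=\int_0^\pi F(se^{i\vartheta})\sin\vartheta\,d\vartheta$. Integrate the inequality $\Delta F\ge0$ against $\sin\vartheta$, and integrate by parts in $\vartheta$. The boundary terms vanish, and we obtain
$$\big(s^3(m/s)'\big)'=s^2m''+sm'-m\ge0.$$
Since $s^3(m/s)'\to0$ as $s\to0$, the ratio $m(s)/s$ is nondecreasing. Its limit at $0$ is $\pi/2$ times the derivative above. That derivative is thus at most $2m(s)/(\pi s)$. Jensen's inequality for the probability measure $\frac12\sin\vartheta\,d\vartheta$ finishes the proof. ∎

By Proposition 7 and Markov's inequality, outside an event of probability at most $\lambda^{-2}$, every tame $\omega$ satisfies
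$$\frac12\int_0^\pi\big\|V_\omega(\tfrac\beta2e^{i\vartheta})\Pi\big\|_{\rm HS}^2\sin\vartheta\,d\vartheta\le\lambda^{n+2}e^{\eta\beta T}.$$
Call such tame $\omega$ *good*. Apply Lemma 10 with $B=H+W_\omega$ and $s=\beta/2$. For good $\omega$ and **every** unit vector $u\in\operatorname{ran}\Pi$,
$$\frac1T\int_0^T\langle Ae^{-itB}u,e^{-itB}u\rangle\,dt\le\frac4\pi\Big(\frac{n+2}{\beta L}+\eta\Big)\le2\eta.\tag{10}$$

### 4.6. Conclusion

Choose $\epsilon>0$ so that $2\|A\|L\epsilon\le\eta/2$ for all $g\in\mathcal K$ and all large $\lambda$. For integer $\lambda$, let $\mathcal B_\lambda$ be the open set of metrics $g'$ for which there are $\mu\in[\lambda,\lambda+1]$ and a unit vector $u\in L^2(M,g')$ with
$$\|(\Delta_{g'}+\mu^2)u\|<\frac{\epsilon\lambda}{\log\lambda},\qquad\operatorname{Re}\langle\operatorname{Op}_{1/\lambda}(a)u,u\rangle_{g'}>\bar a_{g'}+3\eta.\tag{11}$$

We claim that $g_\omega\notin\mathcal B_\lambda$ when $\omega$ is good and $\lambda$ is large. Suppose $u$ satisfies the first inequality in (11) for $g'=g_\omega$. Put $\mathsf e=(\mu^2-\lambda^2)/(2\lambda)=O(1)$. Lemma 4 gives $\|(B-\mathsf e)u\|\le\epsilon/\log\lambda$. Hence
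$$\|e^{-itB}u-e^{-it\mathsf e}u\|\le L\epsilon\qquad(0\le t\le T).$$
It also gives $\|Hu\|\le C\sigma\log\lambda$. Since $|P-\lambda|\le2|H|$,
$$\|(1-\Pi)u\|\le2\|Hu\|/D=o(1).$$
Applying (10) to $\Pi u/\|\Pi u\|$ yields
$$\langle Au,u\rangle_g\le2\eta+2\|A\|L\epsilon+o(1)\le\tfrac52\eta+o(1).$$
The conformal factor between $g_\omega$ and $g$ is uniformly $1+o(1)$. So the left side equals $\operatorname{Re}\langle\operatorname{Op}_{1/\lambda}(a)u,u\rangle_{g_\omega}-\bar a_{g_\omega}+o(1)$. The second inequality in (11) therefore fails, which proves the claim.

Lemma 3 now gives $\mathbb P(\mathbf g\in\mathcal K\cap\mathcal B_\lambda)=O(\lambda^{-2})$. By Borel–Cantelli, almost surely on $\{\mathbf g\in\mathcal K\}$, the metric $\mathbf g$ lies in only finitely many $\mathcal B_\lambda$.

Replacing $\operatorname{Op}_{1/\lfloor\mu\rfloor}(a)$ by $\operatorname{Op}_{1/\mu}(a)$ changes it by $o(1)$ in norm. Taking the union over the countably many families $\mathcal K$, we conclude that almost surely, if $\mathbf g$ is Anosov, every sequence as in Theorem 2 satisfies
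$$\limsup_i\operatorname{Re}\langle\operatorname{Op}_{1/\mu_i}(a)u_i,u_i\rangle\le\int a\,d\mu_L+3\eta.$$
Apply this with $\eta=1,\frac12,\frac13,\dots$ and with $\pm a$, for $a$ in a countable dense set of real symbols. Every semiclassical measure of the sequence then equals $\mu_L$. This proves Theorem 2. ∎
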